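# Period-doubling cascades without genericity, and from every change of entropy on a surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sander and Yorke proved that a generic smooth family of maps has period-doubling cascades when its numbers of entry and exit orbits differ. We extend their theorem to non-generic $C^1$ families. For $C^\infty$ surface diffeomorphisms we also remove the counting hypothesis: every path along which topological entropy is not constant contains infinitely many disjoint cascades. Their number grows with the period at an exponential rate at least equal to the maximal entropy on the path, and this bound is optimal. Every such path also contains a homoclinic tangency.

## 1. Introduction

### Terminology

Let $I$ be a compact interval and $M$ a manifold without boundary. A *$C^1$ family* $F=(f_\lambda)_{\lambda\in I}$ is a family of self-maps of $M$ with $f_\lambda(x)$ and $Df_\lambda(x)$ continuous in $(\lambda,x)$. An *orbit* is a set $\{\lambda\}\times O$, where $O$ is a periodic orbit of $f_\lambda$. Orbits carry the Hausdorff metric, and *period* means least period.

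Consider an orbit of period $p$ through $x$, and put $A=Df_\lambda^p(x)$. The eigenvalues of $A$ are its *multipliers*, and the odd part of $p$ is its *type*.

- The orbit is *flip* if $\det(\mathrm{Id}+A)<0$, and *nonflip* otherwise.
- It is *resonant* if some multiplier is a nonreal root of unity.
- Its *virtual periods* are the numbers $pr$, where $r$ is the least period of a vector that is periodic under $A$. The zero vector is allowed.
- If it is hyperbolic and nonflip, its *index* is $(-1)^e$, where $e$ is the number of multipliers in $(1,\infty)$.

A hyperbolic nonflip orbit over $\partial I$ is an *entry orbit* if it has index $+1$ at the left endpoint or index $-1$ at the right endpoint. Otherwise it is an *exit orbit*.

A $C^\infty$ family is *generic* if every nonhyperbolic orbit is a nondegenerate saddle-node, period-doubling or nonresonant Hopf bifurcation.

**Definition.** Let $P$ be an orbit of period $q$. A *cascade from $P$* is a union $C=\bigcup_j C_j$ of compact connected sets of nonflip orbits, all lying in one compact subset of $I\times M$, such that:

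- $P\in C_0\subset C_1\subset\cdots$;
- all periods in $C_j$ divide $2^jq$;
- $C_j$ contains an orbit $P_j$ of period exactly $2^jq$ with multiplier $-1$.

We call $q$ its *base period*.

For a generic family, the components of the space of nonflip orbits are one-manifolds [SY1]. A cascade as defined here is then an arc that contains the tail of a cascade in the sense of [SY1]. Disjoint cascades contain different tails.

### Previous results

The main theorem of Sander and Yorke [SY1, Theorem 2] assumes that $F$ is generic, that its orbits lie in a compact set, and that those over $\partial I$ are hyperbolic. If there are $K$ entry orbits and $J<K$ exit orbits, then all but $J$ entry orbits lead to distinct cascades. A version for each type separately is stated in [SY2]. That paper raises the non-generic case and identifies the obstacle: periods can drop in a limit of generic families.

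Without genericity, Yorke and Alligood [YA] treated the formation of a horseshoe with at most one unstable direction. Franks [Fr] obtained a weaker kind of cascade under a parity condition on all boundary orbits of the given type.

The general results linking cascades to chaos [SY1, SY3, SY4] assume genericity. Theorem 1 of [SY3] also requires finitely many orbits at one endpoint, and that all but finitely many orbits at the other endpoint have the same unstable dimension. On surfaces, these hypotheses exclude a horseshoe that coexists with infinitely many sinks. They also exclude area-preserving families with elliptic orbits, and they can rarely be verified for a given family.

Pujals and Sambarino [PS] showed that a smooth surface diffeomorphism at which entropy is not locally constant is a $C^1$ limit of diffeomorphisms with homoclinic tangencies. For the converse direction see [BT].

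### New results

**Theorem 1.** Let $F$ be a $C^1$ family on an $N$-manifold. Let $V\subset I\times M$ be relatively open with compact closure. Assume that every orbit contained in $\overline V$ is contained in $V$, and that the orbits in $V$ over $\partial I$ are hyperbolic.

Fix an odd $d$, and suppose $V$ contains $J_d<\infty$ exit orbits of type $d$. Then all but at most $J_d$ entry orbits $P$ of type $d$ in $V$ have the following properties, where $q$ is the period of $P$.

(a) There are compact connected sets $C_0\subset C_1\subset\cdots$ of orbits in $V$, with $P\in C_0$ and all periods in $C_j$ dividing $2^jq$. Each $C_j$ contains an orbit $P_j$ with virtual period $2^jq$ at which $Df_\lambda^{2^jq}$ has eigenvalue $-1$. All nonresonant orbits in $C=\bigcup C_j$ are nonflip.

(b) If $N\le2$, or if $V$ contains no resonant orbit, then $C$ is a cascade from $P$. If $F$ is generic, these cascades can be taken to be pairwise disjoint arcs.

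(c) If $N=2$ and the $f_\lambda$ are local diffeomorphisms, then for each $j\ge1$, $C$ contains an orbit of period $2^jq$ with purely imaginary multipliers.

(d) The periods in $C$ are unbounded if $N=3$. They are unbounded for every $N$ if $F$ is real analytic and each $f_\lambda$ has finitely many orbits of each period in $V$.

The same holds with "entry" and "exit" exchanged.

For generic $F$, summing over $d$ recovers the Sander–Yorke theorem. For resonant smooth families in dimension at least four that are not covered by (d), we obtain only (a).

Our main result needs no count of orbits. It uses the following setting.

**(S)** $M$ is a surface, and $\lambda\mapsto f_\lambda$ is a path of $C^\infty$ diffeomorphisms, continuous for $C^\infty$ convergence on compact sets. A compact set $Q$ contains all periodic points of all $f_\lambda$.

Put $\Omega_\lambda=\bigcap_{n\in\mathbb Z}f_\lambda^n(Q)$ and $h(\lambda)=h_{\rm top}(f_\lambda|\Omega_\lambda)$, with $h(\lambda)=0$ if $\Omega_\lambda$ is empty. If $M$ is closed, take $Q=M$; then $h$ is the usual topological entropy. Let $\mathcal C(T)$ be the supremum of the sizes of collections of pairwise disjoint cascades with base periods at most $T$.

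**Theorem 2.** Assume (S). If $h$ is not constant, then
$$\liminf_{T\to\infty}\frac1T\log\mathcal C(T)\ \ge\ \max_I h\ >\ 0. \tag{1}$$

More precisely, suppose $b\in I$ is not a local minimum of $h$. Let $I'$ be a neighbourhood of $b$ in $I$, and let $0<\eta<h(b)$. Then for all $m$ in some infinite arithmetic progression, $I'\times M$ contains at least $e^{\eta m}$ pairwise disjoint cascades from period-$m$ saddles of $f_b$. The set of periods in each cascade is exactly $\{m,2m,4m,\dots\}$. Each cascade contains an orbit of period $2^jm$ with purely imaginary multipliers for every $j\ge1$.

These last orbits are sinks if the maps contract area, and are elliptic if the maps preserve area.

For example, suppose one map in the family has finitely many saddles and another has a transverse homoclinic point. The first has zero entropy by Katok's theorem, so there are infinitely many cascades. For diffeomorphisms, this is the horseshoe-creation result of [SY1, Corollary 1] with no genericity, no hyperbolicity at the endpoints, and no restriction on sinks or sources. Theorem 2 also applies when both endpoints are chaotic. Equality can hold in (1), as shown in Section 6.

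**Theorem 3.** Assume (S), and suppose $b$ is not a local minimum of $h$. Then $f_b$ has a saddle orbit whose continuation has homoclinic tangencies at parameters arbitrarily close to $b$.

Consequently, if $M$ is a closed surface and entropy is not locally constant at $f\in\mathrm{Diff}^\infty(M)$, then $f$ is a $C^\infty$ limit of diffeomorphisms with homoclinic tangencies.

**Method.** Theorem 1 combines the oriented arcs of [MY, SY1] with virtual periods [CMY, AY], following the limiting strategy of [YA].

The main new step is Proposition 4: a drop in entropy destroys an isolated set of intersections between a stable arc and an unstable arc. Its proof uses tools employed by Buzzi, Crovisier and Sarig [BCS], namely rectangles bounded by invariant manifolds, Yomdin's estimate and a dynamical Sard lemma. We then apply Theorem 1 to return maps near these intersections, in the spirit of [GS, YA].

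## 2. Proof of Theorem 1

We use the following facts from [SY1, Propositions 1–2 and Theorem 1]; see also [MY].

**(G)** Every $C^1$ family is a limit of generic families, with maps and $x$-derivatives converging uniformly on compact sets.

Let a generic family be given, let $q=2^\nu d$, and suppose its orbits over $\partial I$ of periods $d,2d,\dots,q$ are hyperbolic. Then the nonflip orbits of these periods form a closed set, which is an oriented one-manifold. Its boundary consists of the entry orbits (initial points), the exit orbits (terminal points), and the period-doubling orbits of period $q$. The period is locally constant on this manifold, except at period-doubling orbits of period $p<q$. There it equals $p$ on one side and $2p$ on the other. This description is local in the space of orbits.

**Lemma 1** ([CMY]). Let $F_\nu\to F$ as in (G). A limit of orbits of $F_\nu$ of period $n$ is an orbit of $F$ with virtual period $n$.

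*Proof.* Let points $(\lambda_\nu,x_\nu)$ of these orbits converge to $(\lambda,x)$. The period $p$ of $x$ divides $n$. Put $r=n/p$, $H_\nu=f_{\nu,\lambda_\nu}^p$ and $A=Df_\lambda^p(x)$, and work in a chart at $x$.

Let $s$ be a proper divisor of $r$. Then $\Delta_\nu=H_\nu^sx_\nu-x_\nu$ is nonzero, and along a subsequence $\Delta_\nu/|\Delta_\nu|\to v$. Divide the identity
$$\sum_{0\le i<r/s}\big(H_\nu^{is}(H_\nu^sx_\nu)-H_\nu^{is}(x_\nu)\big)=0$$
by $|\Delta_\nu|$ and pass to the limit. This gives $\sum_{i<r/s}A^{is}v=0$, so $A^rv=v$ and $A^sv\ne v$.

Thus each $\ker(A^s-\mathrm{Id})$ is a proper subspace of $\ker(A^r-\mathrm{Id})$. A vector of the latter outside these finitely many subspaces has least period $r$. ∎

**Construction and part (a).** Put $q_\nu=2^\nu d$. Over $\partial I$, the family $F$ has finitely many orbits in $V$ of period dividing $q_\nu$, since they are hyperbolic and form a compact set. By compactness and (G), choose generic $F_\nu\to F$ such that, among orbits of period dividing $q_\nu$:

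- every orbit of $F_\nu$ in $\overline V$ lies in $V$;
- those over $\partial I$ are exactly the continuations of those of $F$, lie within $1/\nu$ of them, and have the same periods, flip status and indices.

The nonflip orbits of $F_\nu$ in $V$ of periods $d,\dots,q_\nu$ form a compact oriented one-manifold. The arc starting at an entry orbit ends either at an exit orbit or at a period-doubling orbit of period $q_\nu$.

Call an entry orbit of $F$ *$\nu$-bad* if its period is one of $d,\dots,q_\nu$ and the arc from its continuation ends at an exit orbit. At most $J_d$ orbits are $\nu$-bad. After passing to a diagonal subsequence, each entry orbit is either $\nu$-bad for all large $\nu$ or for no large $\nu$. At most $J_d$ orbits are of the first kind.

Let $P$ be of the second kind, with type $d$ and period $q$. For fixed $j$ and large $\nu$, let $P_{j,\nu}$ be the first period-doubling orbit of period $2^jq$ on its arc. Let $C_{j,\nu}$ be the initial subarc ending at $P_{j,\nu}$. By (G), periods on $C_{j,\nu}$ divide $2^jq$, and $C_{j,\nu}\subset C_{j+1,\nu}$.

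Pass to a diagonal subsequence along which $P_{j,\nu}\to P_j$ and $C_{j,\nu}\to C_j$ for every $j$, in the Hausdorff sense. Each $C_j$ is a compact connected set of orbits in $\overline V$, hence in $V$. Lemma 1 and continuity give the stated properties of $P_j$.

A nonresonant flip orbit has no virtual period other than its period. By Lemma 1, orbits of bounded period converging to it eventually have that same period, and so are flip. Hence it cannot lie in $C_j$. This proves (a).

**Part (b), and the case $N=3$ of (d).** Let $P_j$ have period $p$ and derivative $A$, and put $r=2^jq/p$. Then $A$ has a vector of least period $r$ and an eigenvalue $\mu$ with $\mu^r=-1$.

- If $r=2$, then $-1,i,-i$ are eigenvalues.
- If $r\ge3$, then $A$ has a nonreal eigenvalue $\zeta$ with $\zeta^r=1$, and $\zeta,\bar\zeta,\mu$ are distinct.

So $r>1$ forces both $N\ge3$ and resonance. Moreover, a resonant orbit in dimension two has no real multiplier and is nonflip. This proves the first assertion of (b). For generic $F$, take $F_\nu=F$; arcs from different entry orbits are then disjoint.

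If $N=3$ and $r\ge3$, then $\mu$ is real. Hence $r$ is odd and divides $d$. In all cases with $N=3$ we therefore have $p\ge2^jq/\max(2,d)$, which is unbounded.

**Part (c).** Take the last orbit on $C_{j,\nu}$ of period less than $2^jq$. It is a period-doubling orbit of period $2^{j-1}q$. Follow $B=Df_{\nu,\lambda}^{2^jq}$ from this orbit to $P_{j,\nu}$.

Initially $B$ is a square, and for large $\nu$ its determinant never vanishes. So $\det B>0$ throughout. The trace starts at $1+\det B$ and ends at $-1-\det B$. It therefore vanishes at some orbit of period $2^jq$.

At a limit of these orbits, $Df_\lambda^{2^jq}$ has purely imaginary eigenvalues and so fixes no nonzero vector. By Lemma 1, the period of the limit is exactly $2^jq$.

**The analytic case of (d).** Suppose all periods in $C$ divide some $p$. Let $X$ be the set of points $(\lambda,x)$ with $f_\lambda^px=x$ whose orbits lie in $V$. It is compact and is open in $\{\lambda\in I,\ f_\lambda^px=x\}$. Thus it is a compact semianalytic set with finite fibres over $I$, and so a finite union of points and analytic arcs.

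On each arc, $\det(Df^p_\lambda-\zeta\,\mathrm{Id})$ vanishes identically for at most $N$ values of $\zeta$. For every other $\zeta$ it has countably many zeros. Hence there is $e$ such that, outside a countable subset of $X$, all roots of unity in the spectrum of $Df_\lambda^p$ have order at most $e$. Outside that subset, all virtual periods divide $p\cdot e!$.

Choose $i$ with $2^iq>p\cdot e!$ and put $j=i+2^N$. Consider the final subarc of $C_{j,\nu}$ that starts at its last orbit of period $2^iq$. The periods on this subarc are exactly $2^iq,\dots,2^jq$.

By Lemma 1, a limit of these subarcs is a countable connected metric space, hence a single orbit. That orbit has at least $2^N+1$ virtual periods. This is impossible, because the least period of a periodic vector is the least common multiple of the orders of some subset of the eigenvalues.

Finally, reversing the parameter exchanges entry and exit orbits. ∎

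## 3. Horseshoes on surfaces

From now on assume (S).

### Three known theorems

The following results are usually stated on closed manifolds. Their proofs involve only a neighbourhood of a compact invariant set, and we use them in that form.

**(N)** (Newhouse [Ne].) The entropy $h_\mu(f_\lambda)$ is upper semicontinuous in $(\lambda,\mu)$, where $\mu$ ranges over invariant probabilities supported in $Q$. Hence $h$ is upper semicontinuous, and each nonempty $\Omega_\lambda$ carries an ergodic measure of entropy $h(\lambda)$.

**(K)** (Katok [KH, Supplement], in the form given in [BCS, §2].) Let $\mu$ be a compactly supported ergodic measure of positive entropy for a smooth surface diffeomorphism $f$. For each $\eta<h_\mu(f)$ there is a hyperbolic horseshoe $\Gamma$ of entropy greater than $\eta$ that is homoclinically related to $\mu$. Any two such horseshoes are homoclinically related: for any periodic orbits $O,O'$ in their union, $W^u(O)$ has a transverse intersection with $W^s(O')$.

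After passing to a subhorseshoe of almost the same entropy (for instance by Krieger's embedding theorem), we may assume
$$\Gamma=\Lambda\sqcup f\Lambda\sqcup\dots\sqcup f^{t-1}\Lambda,$$
where $f^t|\Lambda$ is conjugate to a full shift.

**(Y)** (Yomdin [Yo].) Let $f=f_\lambda$ and $d_n(x,y)=\max_{0\le j\le n}d(f^jx,f^jy)$. Let $\gamma:[0,1]\to M$ be a smooth arc and let $\delta>0$. For all sufficiently small $\varepsilon>0$ there is $c$ such that, for all $n$ and all $x\in\Omega_\lambda$,
$$\operatorname{length}\big(f^n\circ\gamma\,\big|\,\{t:d_n(\gamma(t),x)\le2\varepsilon\}\big)\le c\,e^{\delta n}.$$

### Rectangular horseshoes

Identify $R=[-1,1]^2$ with a square inside a smooth chart, and use the maximum norm. A *rectangular horseshoe* for $f$, with return time $\tau$ and $k$ symbols, consists of smooth maps $(A_i,B_i):R\to\operatorname{int}R$ for $0\le i<k$ with the following properties. We write $g=f^\tau$.

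- **(R1)** The derivative of $(A_i,B_i)$ has norm less than $1/4$, and
$$g(A_i(x',y),y)=(x',B_i(x',y)).$$
- **(R2)** With $R_i=\{(A_i(x',y),y):(x',y)\in R\}$, the sets $f^s(R_i)$, for $0\le s<\tau$ and $0\le i<k$, are pairwise disjoint.

Thus $R_i$ is a vertical strip and $gR_i$ is a horizontal strip. A point $z\in R_i$ is interior to $R_i$ exactly when $z$ and $gz$ both lie in $\operatorname{int}R$. Also $R_i\cap gR_j\subset\operatorname{int}R$. By the implicit function theorem, this structure persists and varies continuously under small perturbations of $f$.

If $Dg(v_1,v_2)=(v_1',v_2')$ at a point of $R_i$, then (R1) gives
$$\max(|v_1|,|v_2'|)\le\tfrac14\max(|v_1'|,|v_2|). \tag{2}$$
The same inequality holds for differences of points in one strip. So $Dg$ maps the cone $\mathcal K^u=\{|v_2|\le|v_1|\}$ strictly into itself and expands its vectors by at least $4$. Likewise $Dg^{-1}$ preserves and expands $\mathcal K^s=\{|v_1|\le|v_2|\}$.

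For a word $w=w_0\dots w_{\ell-1}$, put
$$R_w=\{z:g^iz\in R_{w_i}\text{ for }0\le i<\ell\}.$$
Given $y_0=y$ and $x_\ell=x'$, the equations $x_i=A_{w_i}(x_{i+1},y_i)$ and $y_{i+1}=B_{w_i}(x_{i+1},y_i)$ have a unique solution by the contraction principle. This gives continuous functions $A_w,B_w$ on $R$ with
$$R_w=\{(A_w(x',y),y)\},\qquad g^\ell(A_w(x',y),y)=(x',B_w(x',y)).$$
By (2), the width of $R_w$ and the height of $g^\ell R_w$ are at most $2\cdot4^{-\ell}$.

For an infinite word $\omega$, let $\omega|L$ denote its first $L$ letters. The *stable leaf* $\hat S_\omega=\bigcap_LR_{\omega|L}$ is a graph $x=\sigma_\omega(y)$. Each $R_i$ contains one fixed point $p_i$ of $g$, which is a saddle. Its *unstable leaf* $\hat U_i=\bigcap_Lg^LR_{i^L}$ is a graph over the $x$-axis. These leaves are smooth pieces of invariant manifolds. They have slope at most $1/4$ as graphs and depend continuously on $f$.

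**Lemma 2.** Let $\Gamma$ be as in (K), with entropy greater than $\eta\ge0$. Then there is a rectangular horseshoe with $k\ge6$, with $k-2>e^{\eta\tau}$, and with all $p_i\in\Gamma$.

*Proof.* Let $f^t|\Lambda$ be the full shift on $s$ symbols. Consider the words
$$\alpha=0^L\,1v_1\,1v_2\cdots1v_r\,1^L,\qquad |v_i|=L-1.$$
There are $k=s^{r(L-1)}$ of them. No proper suffix of one is a prefix of any of them, because $0^L$ occurs only at the start and every word ends in $1$. Put $\tau=t(r+2)L$. The inequalities for $k$ hold when $r$ and $L$ are large.

As $L\to\infty$, the periodic points $z_\alpha$ with itineraries $\alpha^\infty$ tend uniformly to the point $z_*$ with itinerary $\dots11.00\dots$. Take a chart centred at $z_*$ with axes tangent to $E^u$ and $E^s$. Let $R$ be a small square in this chart, rescaled to $[-1,1]^2$.

Now take $L$ large and apply the graph transform [KH, §6.2] along the orbit of $z_\alpha$. It gives a full-height strip $R_\alpha\ni z_\alpha$ that $f^\tau$ maps onto a full-width strip. Horizontal segments in $R_\alpha$ are stretched exponentially onto graphs of small slope. The symmetric statement holds for vertical segments and $f^{-\tau}$. This is (R1).

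The points of $R_\alpha$ shadow $z_\alpha$ for $\tau$ steps, with an error that is small when $R$ is small. Choose $R$ so that this error is less than half the least distance between the sets $f^e(\Lambda_c)$, where $0\le e<t$ and $\Lambda_c$ is the cylinder of the symbol $c$.

Suppose $f^jR_\alpha$ meets $R_{\alpha'}$, with $0\le j<\tau$. Shadowing shows that $t$ divides $j$, and that deleting the first $j/t$ letters of $\alpha$ leaves a prefix of $\alpha'$. So $j=0$ and $\alpha=\alpha'$. This is (R2). ∎

The next lemma is a case of the dynamical Sard lemma of [BCS]. We include a proof.

**Lemma 3.** Let $\gamma$ be a smooth arc. For almost every $\omega\in\{0,1\}^{\mathbb N}$, with respect to the fair Bernoulli measure, $\gamma$ has no tangency with $\hat S_\omega$ in $\operatorname{int}R$.

*Proof.* We use two standard properties of the stable lamination of a smooth surface horseshoe [PT, Chapter 4 and Appendix 1]. The functions $\sigma_\omega$ are uniformly bounded in each $C^r$ norm. The holonomy is Lipschitz, so
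$$\sup|\sigma_\omega-\sigma_{\omega'}|\le c\,\inf|\sigma_\omega-\sigma_{\omega'}|. \tag{3}$$
Also, $g$ is Lipschitz on the strips, and the strips are disjoint. So there is $\rho\in(0,1)$ such that
$$\omega|j\ne\omega'|j\quad\Longrightarrow\quad\inf|\sigma_\omega-\sigma_{\omega'}|\ge\rho^j. \tag{4}$$

By a countable subdivision, we may assume that $\gamma=(\gamma_1,\gamma_2)$ is a compact arc in $\operatorname{int}R$. Let $E$ be the set of times $t$ at which $\gamma$ is tangent to a leaf $\hat S_{\omega(t)}$ with $\omega(t)\in\{0,1\}^{\mathbb N}$. For $t_0\in E$, put $\psi=\gamma_1-\sigma_{\omega(t_0)}\circ\gamma_2$.

Let $t\in E$ and $D=\sigma_{\omega(t)}-\sigma_{\omega(t_0)}$. Then $\psi$ and $D\circ\gamma_2$ have the same value and derivative at $t$. The interpolation inequality $\|D'\|_\infty\le c_r\|D\|_\infty^{1-1/r}\|D\|_{C^r}^{1/r}$ and (3) give
$$|\psi'(t)|\le c'_r|\psi(t)|^{1-1/r}\qquad(t\in E).$$
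Suppose $\psi$ vanishes to finite order $e$ at $t_0$, and take $r>e$. This inequality then fails for all $t\ne t_0$ near $t_0$. So $t_0$ is isolated in $E$, and there are only countably many such $t_0$.

At every other $t_0\in E$, Taylor's formula gives $|\psi(t)|\le c''_r|t-t_0|^r$, with $c''_r$ independent of $t_0$. By (4), two such times at distance less than $(\rho^j/c''_r)^{1/r}$ have the same $\omega|j$. The corresponding words therefore lie in $O(\rho^{-j/r})$ cylinders, each of measure $2^{-j}$. Choose $r$ with $\rho^{-1/r}<2$ and let $j\to\infty$. ∎

## 4. A drop in entropy destroys an isolated set of intersections

Suppose $b$ is not a local minimum of $h$, and fix $I'$ and $\eta$ as in Theorem 2. By (N), $f_b$ has an ergodic measure $\mu$ of entropy $h(b)>0$. Apply (K) to $\mu$, and then Lemma 2. This gives a rectangular horseshoe for $f_b$ with $k\ge6$ and $k-2>e^{\eta\tau}$.

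Choose $a$ with $h(a)<h(b)$, so close to $b$ that the interval between them lies in $I'$ and the rectangular horseshoe persists on it. Reversing the parameter if necessary, assume $a<b$. The maps $f$ and $g$, the strips and the leaves now depend on $\lambda\in[a,b]$. We often omit $\lambda$ from the notation.

Call a symbol $i$ *extreme* if $R_i$ is the leftmost or rightmost vertical strip, or if $gR_i$ is the top or bottom horizontal strip. Relabel the symbols so that $0$ and $1$ are not extreme.

**Proposition 4.** There exist $n\ge1$, $\omega\in\{0,1\}^{\mathbb N}$ and a relatively open set $W\subset[a,b]\times M$ with compact closure such that:

- **(W1)** $\overline W$ misses $\{a\}\times M$, and both $z$ and $f_\lambda^{-n}z$ lie in $\operatorname{int}R$ for every $(\lambda,z)\in\overline W$.
- **(W2)** The set $Y=\{(\lambda,z)\in\overline W:z\in\hat S_\omega\cap f_\lambda^n\hat U_0\}$ is contained in $W$.
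- **(W3)** The slice $Y_b$ of $Y$ over $b$ is nonempty and consists of finitely many transverse intersections.

*Proof.*

**Step 1: arcs that never meet at their endpoints.** Let $U$ be the subarc of $\hat U_0$ between the stable leaves of the fixed points in the leftmost and rightmost strips. It contains $p_0$ in its interior. Let $S_\omega$ be the subarc of $\hat S_\omega$ between the unstable leaves of the fixed points in the top and bottom strips. These arcs lie in $\operatorname{int}R$. For $\omega\in\{0,1\}^{\mathbb N}$, the arcs $U$ and $S_\omega$ cross transversally at a point interior to both.

By Lemma 3, choose distinct $\omega,\omega'\in\{0,1\}^{\mathbb N}$, neither eventually constant, with the following property. The arcs $S=S_\omega$ and $S'=S_{\omega'}$ are transverse to $f^nU$ for every $n\ge0$, at both $\lambda=a$ and $\lambda=b$.

We claim that for all $\lambda$ and $n$,
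$$\text{no point of }f^nU\cap(S\cup S')\text{ is an endpoint of }f^nU,\ S\text{ or }S'. \tag{5}$$
The forward $g$-orbit of an endpoint of $f^nU$ converges. That of a point of $S\cup S'$ visits both $R_0$ and $R_1$ infinitely often, so does not converge.

The backward $g$-orbit of an endpoint of $S$ or $S'$ converges to some $p_i$ with $i\ne0$. That of a point of $f^nU$ converges to $f^np_0$, which differs from $p_i$ by (R2). This proves (5).

Parametrize $U$ by $\gamma_\lambda:[0,1]\to U$, affinely in the $x$-coordinate. Let $\kappa_n(\lambda)$ be the largest length of a sequence $t_1<t_2<\cdots$ such that the points $f_\lambda^n\gamma_\lambda(t_i)$ lie alternately on $S$ and $S'$. It is finite, because $S$ and $S'$ are disjoint compact sets.

**Step 2: few alternations at $a$.** We show that
$$\limsup_n\tfrac1n\log\kappa_n(a)\le h(a). \tag{6}$$
Work at $\lambda=a$. Fix $\delta>0$, and take $\varepsilon<\operatorname{dist}(S,S')$ as in (Y). Let $E_n\subset\Omega_a$ be $\varepsilon$-dense in $\Omega_a$ for $d_n$, with $|E_n|\le c'e^{n(h(a)+\delta)}$.

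Let $t_1<\dots<t_\kappa$ be an alternating sequence. Each $f^n\gamma(t_i)$ is a transverse intersection of invariant manifolds of one transitive horseshoe. By the Birkhoff–Smale theorem it is a limit of periodic points. The closure of the periodic points is invariant and lies in $Q$, so $\gamma(t_i)\in\Omega_a$.

For $i<\kappa$, let $t_i'$ be the first time after $t_i$ at which $d_n(\gamma(t_i'),\gamma(t_i))=\varepsilon$. Then $t_i'<t_{i+1}$, so the intervals $[t_i,t_i']$ are disjoint. Each arc $\gamma[t_i,t_i']$ lies within $d_n$-distance $2\varepsilon$ of a point of $E_n$. Its image under some $f^j$ with $j\le n$ has length at least $\varepsilon$.

Since $d_j\le d_n$, summing (Y) over $x\in E_n$ and $j\le n$ gives
$$(\kappa-1)\varepsilon\le|E_n|\,(n+1)\,c\,e^{\delta n}.$$
As $\delta$ is arbitrary, (6) follows.

**Step 3: many alternations at $b$.** Work at $\lambda=b$. Since $h_\mu(f_b)>h(a)$, we can apply (K) and Lemma 2 again to the same measure $\mu$. This gives a second rectangular horseshoe, with square $R'$, return time $\tau'$ and $k'$ symbols, such that $\log k'>\tau'h(a)$. It need not persist on $[a,b]$.

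Let $p'$ be one of its fixed points and $\hat U'$ the unstable leaf of $p'$. By (K), the orbits of $p'$ and $p_0$ are homoclinically related.

Call the graph in $R'$ of a 1-Lipschitz function on $[-1,1]$ a *horizontal curve*. Such curves have three properties.

1. By (R1) and (2), the $f^{\tau'}$-image of a horizontal curve contains $k'$ disjoint horizontal curves, one in each horizontal strip.
2. By the inclination lemma, some $f^{n_1}U$ contains a horizontal curve.
3. There is $n_2$ such that the $f^{n_2}$-image of every horizontal curve meets both $S$ and $S'$.

To see the third property, note that by the inclination lemma some iterate of $\hat U'$ contains an arc $C^1$-close to $U$. That arc crosses both $S$ and $S'$. So the same iterate of any graph uniformly close to $\hat U'$ also meets both. Following the branch of $p'$ a fixed large number of times turns every horizontal curve into such a graph.

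Hence, for $n=n_1+j\tau'+n_2$, the curve $f^nU$ contains $(k')^j$ disjoint subarcs, each meeting both $S$ and $S'$. So $\kappa_n(b)\ge(k')^j$. By (6), we can fix $n\ge1$ with
$$\kappa_n(b)>\kappa_n(a).$$

**Step 4: a component that does not reach $a$.** In the rectangle $[a,b]\times[0,1]$, put
$$Z=\{(\lambda,t):f_\lambda^n\gamma_\lambda(t)\in S\},$$
and define $Z'$ in the same way using $S'$. These are disjoint compact sets. Take an alternating sequence $t_1<\dots<t_\kappa$ at $b$, with $\kappa=\kappa_n(b)$. Let $D_i$ be the component of $Z\cup Z'$ that contains $(b,t_i)$.

Suppose each $D_i$ contains a point $(a,s_i)$. The continua $D_i$ and $D_{i+1}$ are disjoint, since one lies in $Z$ and the other in $Z'$. Disjoint continua in a disc cannot join linked pairs of boundary points. Hence $s_i<s_{i+1}$ for every $i$. This gives $\kappa_n(a)\ge\kappa$, a contradiction.

So some $D_i$ misses $\{\lambda=a\}$. Exchanging $\omega$ and $\omega'$ if necessary, assume $D_i\subset Z$. A component of a compact metric space is the intersection of its open-and-closed neighbourhoods. So there is an open-and-closed subset $Z_0$ of $Z$ that contains $D_i$ and misses $\{\lambda=a\}$.

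Let $Y$ be the image of $Z_0$ under the embedding $(\lambda,t)\mapsto(\lambda,f_\lambda^n\gamma_\lambda(t))$. It is compact. By (5), it is also open in the set $\{(\lambda,z):z\in\hat S_\omega\cap f_\lambda^n\hat U_0\}$ of intersections of the full leaves. Any sufficiently small open neighbourhood $W$ of $Y$ therefore satisfies (W1) and (W2). Property (W3) holds by the choice of $\omega$ and $\omega'$. ∎

## 5. Proofs of Theorems 2 and 3

Keep $n,\omega,W,Y$ from Proposition 4. The compact sets
$$X_L=\{(\lambda,z)\in\overline W:\ z\in R_{\omega|L},\ \ f^{-n}z\in g^LR_{0^L}\}$$
decrease to $Y$. Thus, for large $L$, the set $X_L$ lies in $W$, and its slice over $b$ is as close to $Y_b$ as we wish.

### Proof of Theorem 2

Take $L\ge n$ large, and consider the words
$$w=(\omega|L)\ 2\ 0^L\ 3\ v\ 0^L,$$
where $v$ is any word that avoids the symbols $2$ and $3$. These two symbols serve as markers. All lower bounds imposed on $L$ below are independent of $v$.

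Let $\ell=|w|$, $m=n+\tau\ell$ and $G_\lambda=f_\lambda^m=f_\lambda^n\circ g_\lambda^\ell$. Put
$$V_w=\{(\lambda,z)\in W:g^iz\in\operatorname{int}R_{w_i}\text{ for }0\le i<\ell\},$$
$$K_w=\{(\lambda,z)\in\overline W:z\in R_w\}.$$
Then $V_w$ is open, $K_w$ is compact, and $\overline{V_w}\subset K_w$. We check the hypotheses of Theorem 1 for the family $G$ on $V_w$.

**Step 1: every $G$-orbit in $K_w$ lies in $X_L\cap V_w$.** Each point $z$ of such an orbit belongs to $R_w\cap f^ng^\ell R_w$. Since $w$ begins with $\omega|L$ and ends with $0^L$, we have $(\lambda,z)\in X_L\subset W$.

By (W1), the points $z$ and $g^\ell z=f^{-n}Gz$ lie in $\operatorname{int}R$. For $0<i<\ell$, we have $g^iz\in R_{w_i}\cap gR_{w_{i-1}}\subset\operatorname{int}R$. Hence $g^iz\in\operatorname{int}R_{w_i}$ for all $i<\ell$.

**Step 2: all boundary orbits are saddles.** By (W1), there are no orbits in $V_w$ over $a$.

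Work at $b$, and let $\zeta\in Y_b$. By (2), a vector at $\zeta$ that is not tangent to $\hat S_\omega$ is carried into the interior of $\mathcal K^u$ by $Dg^j$ for all large $j$. Also, the nested cones $Dg^j(\mathcal K^u)$ at $f^{-n}\zeta$ shrink to the tangent line of $\hat U_0$.

By the transversality in (W3), there is therefore $j$ such that
$$\Theta(z)=D(g^jf^ng^j)(g^{-j}f^{-n}z)$$
maps $\mathcal K^u$ strictly into itself for each $z\in Y_b$. The same holds on a neighbourhood of $Y_b$, on which $\|\Theta^{\pm1}\|\le c$ for some $c$. Taking complements, $\Theta^{-1}$ preserves $\mathcal K^s$ there. Choose $L$ so large that this neighbourhood contains the slice of $X_L$ over $b$, and that $L>2j$ and $4^{L-2j}>2c$.

Let $z$ belong to a $G_b$-orbit in $V_w$. Then
$$DG(g^jz)=\Theta(Gz)\,Dg^{\ell-2j}(g^jz).$$
This map preserves $\mathcal K^u$ and expands its vectors by at least $2$. Its inverse does the same to $\mathcal K^s$. So the orbit is a hyperbolic saddle.

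A nonflip saddle has index $-1$. Hence $V_w$ contains no exit orbit, and every nonflip orbit in $V_w$ over $b$ is an entry orbit.

**Step 3: there is a nonflip fixed point over $b$.** Write $\hat U_0$ as a graph $y=u(x)$. By (W3), a point of $Y_b$ gives a nondegenerate zero of
$$\Phi(x',y)=f_b^n(x',u(x'))-(\sigma_\omega(y),y).$$
On a small fixed disc around this zero, the map
$$\Phi_w(x',y)=f_b^n(x',B_w(x',y))-(A_w(x',y),y)$$
differs from $\Phi$ by $O(4^{-L})$. By Brouwer degree, $\Phi_w$ has a zero in the disc when $L$ is large. This zero gives a fixed point of $G_b$ in $K_w$, hence in $V_w$.

By Step 1, the fixed points of $G$ in $V_w$ form a compact set. Homotopy invariance shows that their total fixed point index over $b$ equals that over $a$, which is zero. Flip saddles have fixed point index $+1$ and nonflip saddles have fixed point index $-1$. So there is a nonflip fixed saddle over $b$.

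Now apply Theorem 1 with $d=1$ and $J_1=0$. It gives a cascade $C_w$ for $G$ in $V_w$, starting from this saddle and satisfying (c). The set of $G$-periods in $C_w$ is $\{1,2,4,\dots\}$.

**Step 4: from $G$ back to $f$.** Let $w$ and $w'$ be words of the above form with the same length. Suppose that, at one parameter, the $G$-orbit of a periodic point $z$ lies in $R_w$, and the $G$-orbit of $f^sz$ lies in $R_{w'}$. We claim that
$$m\mid s\qquad\text{and}\qquad w=w'. \tag{7}$$

Call a time $t$ *controlled* if $t\equiv i\tau+e\pmod m$ with $0\le i<\ell$ and $0\le e<\tau$. At such a time, $f^tz\in f^eR_{w_i}$. Two uncontrolled times differ by less than $n$ or by more than $\tau\ell$.

The markers of $w'$ give $f^{s+L\tau}z\in R_2$ and $f^{s+(2L+1)\tau}z\in R_3$. These two times differ by $(L+1)\tau$, which lies in $[n,\tau\ell]$. So at least one of them is controlled. At that time, (R2) forces $e=0$ and forces $w_i$ to be the corresponding marker.

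Each marker occurs exactly once, and at the same position in $w$ and $w'$. Therefore $m\mid s$. Then $f^sz\in R_w\cap R_{w'}$, so $w=w'$. This proves (7).

Apply (7) with $w'=w$ and $s$ equal to the $f$-period of $z$. It shows that an orbit in $C_w$ of $G$-period $2^j$ has $f$-period exactly $2^jm$. Its multipliers for $f$ and for $G$ are then the same. The map $O\mapsto\bigcup_{0\le s<m}f_\lambda^sO$ is continuous, so it carries $C_w$ to a cascade for $F$ with all the stated properties.

By (7), different words of length $\ell$ give disjoint cascades. There are $(k-2)^{\ell-3L-2}$ such words. Since $k-2>e^{\eta\tau}$, this number exceeds $e^{\eta m}$ for all large $\ell$. This proves the precise statement.

**Step 5: inequality (1).** Suppose $h$ is not constant. By (N), the set where $h$ attains its maximum is a nonempty, closed, proper subset of $I$. Any boundary point $b$ of this set relative to $I$ is not a local minimum of $h$.

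Apply the precise statement at $b$. For large $T$, the progression contains some $m\in(T-\tau,T]$, so $\mathcal C(T)\ge e^{\eta(T-\tau)}$. Letting $\eta$ increase to $h(b)$ proves (1). ∎

### Proof of Theorem 3

Let $\tilde\omega=(\omega|L)0^\infty$, so that $\hat S_{\tilde\omega}\subset W^s(p_0)$. For large $L$, the compact set
$$\tilde Y=\{(\lambda,z)\in\overline W:z\in\hat S_{\tilde\omega}\cap f_\lambda^n\hat U_0\}$$
lies in $X_L\subset W$. It has a point over $b$, because the transverse intersections in (W3) persist. By (W1), it has no point over $a$, and all its points are interior to both curves.

If all these intersections were transverse, the projection of $\tilde Y$ to $[a,b]$ would be both open and closed. This is impossible, since the projection contains $b$ but not $a$. So the orbit of $p_0$ has a homoclinic tangency at some parameter in $[a,b]$. The saddle $p_0$ does not depend on the choice of $a$, and $a$ can be taken arbitrarily close to $b$. This proves the first assertion.

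For the second, recall that $\mathrm{Diff}^\infty(M)$ is locally path connected. Every neighbourhood of $f$ therefore contains a path with nonconstant entropy. By Step 5 above, the first assertion applies at some point of that path. ∎

## 6. Sharpness and an application

**The rate in (1) is optimal.** Consider the Hénon family
$$f_\lambda(x,y)=(\lambda-x^2+By,\ x),\qquad B\ne0.$$
By [DN], it satisfies (S) on every compact interval. It has no periodic points for very negative $\lambda$, and it has a hyperbolic full two-shift for large $\lambda$. Let $I$ contain parameters of both kinds, so that $h$ is not constant and $\max_I h\ge\log2$.

The complex fixed points of $f_\lambda^m$ are the solutions of
$$x_i^2=\lambda+Bx_{i-1}-x_{i+1},\qquad i\in\mathbb Z/m.$$
This variety projects properly to the $\lambda$-plane, with at most $2^m$ points in each fibre. For large real $\lambda$, all these points are real saddles.

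The additional equation $\det(\mathrm{Id}+Df_\lambda^m)=0$ therefore cuts out a finite set, since any curve in that set would project onto the whole $\lambda$-plane. This equation has degree at most $m$, so Bézout's theorem gives at most $m2^m$ solutions.

Every cascade of base period $m$ contains such a solution, namely its orbit $P_0$. Hence $\mathcal C(T)\le\sum_{m\le T}m2^m$. Together with (1), this gives
$$\lim_{T\to\infty}\tfrac1T\log\mathcal C(T)=\max_I h=\log2.$$

**Dimension two and invertibility are both needed in Theorem 2.** Take the product of an irrational circle rotation with the Hénon family, or with the quadratic family $\lambda-x^2$. In both cases the entropy on the set of bounded trajectories varies, but there are no periodic orbits.

**The standard map.** On the torus, let
$$f_\lambda(x,y)=(x+y+\lambda\sin x,\ y+\lambda\sin x).$$
Then $h(0)=0$, and $f_\lambda$ has transverse homoclinic points for small $\lambda>0$ [Ge]. By Theorem 2, every interval $[0,\varepsilon]$ contains exponentially many disjoint cascades, each containing elliptic orbits of all periods $2m,4m,8m,\dots$. The theorem of [SY1] does not apply here, because this family is not generic and no orbit at $\lambda=0$ is hyperbolic.
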